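\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem*{definition*}{Definition}
\newtheorem{question}{Question}

\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem*{theorema*}{Theorem A}
\newtheorem*{theoremb*}{Theorem B}
\newtheorem*{theoremc*}{Theorem C}
\newtheorem*{corollary*}{Corollary}

\numberwithin{equation}{section}

\newcommand{\Proof}{\noindent {\it Proof.\ }}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\ii}{{\rm i}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sign}{\operatorname{sign}}

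\title{Crofton formulas for prescribed metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Crofton formula, Finsler manifold, zonoid, Nash--Moser theorem}
\subjclass{53C65, 53C60, 58C15}

\begin{document}

\begin{abstract}
We show that every Riemannian metric, in any dimension, locally satisfies a Crofton formula for a family of hypersurfaces with exactly one member tangent to each contact element. We also determine all Finsler metrics with this property.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%

This paper is about an inverse problem in integral geometry: {\sl given a metric, to find hypersurfaces that play the role of the hyperplanes in Crofton's formula.} The metric need not have any symmetry or any totally geodesic hypersurface. We solve the local problem in every dimension.

All Finsler metrics below are reversible, smooth off the zero section, and quadratically convex.

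\begin{definition*}
A {\sl hypersurface geometry} on an $n$-dimensional manifold $M$ is a family of hypersurfaces, parameterized by an $n$-dimensional manifold $\Gamma$, with exactly one member tangent to each contact element, and such that the resulting map $PT^*M \to \Gamma$ is a submersion. A Finsler metric $F$ is a {\sl Crofton metric} if there are a hypersurface geometry and a smooth positive measure $\mu$ on $\Gamma$ such that
\begin{equation}\label{Crofton}
\int F(\dot c(t))\, dt = \int_{\gamma \in \Gamma} \#(\gamma \cap c)\, d\mu(\gamma)
\end{equation}
for every piecewise smooth curve $c$. Intersections are counted in the parameter of $c$.
\end{definition*}

The classical examples are the spaces of constant curvature \cite{Santalo} and the metrics that Busemann \cite{Busemann} and Pogorelov \cite{Pogorelov} built from measures on hyperplanes in their work on Hilbert's fourth problem. On surfaces, the local formula holds for every metric, with $\Gamma$ the space of geodesics; this goes back to Blaschke \cite{Blaschke}. Building on the theory of double fibrations \cite{GS,AF}, \'Alvarez Paiva and Berck \cite{AB} proved that every hypersurface geometry with a smooth positive measure defines a Finsler metric by~(\ref{Crofton}). They identified these metrics in dimension two, and left open how the metric is related to the family in higher dimensions.

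Later work, such as that of Akhiezer and Kazarnovskii \cite{AK} and of Mathis and Stecconi \cite{MS}, also goes from a family of hypersurfaces to a metric. In the opposite direction, Nash's embedding theorem gives a formula like~(\ref{Crofton}) for any Riemannian metric, but with the hyperplane sections of a large Euclidean space, infinitely many of which are tangent to each contact element. With only one member per contact element, (\ref{Crofton}) becomes one nonlinear equation for one unknown function of $2n-1$ variables. We know of no earlier solution for a general Riemannian metric in any dimension $n \geq 3$.

Our results concern first the existence and then the uniqueness of the hypersurfaces.

\medskip
\noindent {\sl Part I. The metrics that satisfy a Crofton formula.}
Say that $F$ is {\sl zonoidal} at $x$ if, in linear coordinates on $T_xM$,
$$
F(x,v) = \int_{S^{n-1}} |\theta \cdot v|\, m(\theta)\, d\theta
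$$
for a smooth, even, positive function $m$. Riemannian metrics and Finsler surfaces are zonoidal at all points. So are Crofton metrics, by \cite[Section~2]{AB}. It turns out that this condition on a single tangent space is the only local obstruction.

\begin{theorema*}
A Finsler metric is a Crofton metric on some neighborhood of a point if and only if it is zonoidal at that point. In particular, every Riemannian metric is locally a Crofton metric.
\end{theorema*}

Theorem~A comes from a stability theorem on a fixed domain. Let $S = S^{n-1}$, $n \geq 2$, and let $B$ be the closed unit ball in $\R^n$. A smooth positive function $m$ on $S \times \R$ with $m(-\theta,-t) = m(\theta,t)$ defines the Busemann--Pogorelov metric
\begin{equation}\label{BP}
F_0(x,v) = \int_S |\theta \cdot v|\, m(\theta, \theta \cdot x)\, d\theta .
\end{equation}

\begin{theoremb*}
For each metric $F_0$ of the form~(\ref{BP}) there are $k$ and $\varepsilon > 0$ such that every Finsler metric $F$ on $B$ with $\|F - F_0\|_{C^k(B \times S)} < \varepsilon$ is a Crofton metric on the interior of $B$.
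\end{theoremb*}

Thus Crofton's formula survives all small perturbations of the metric on a Euclidean or hyperbolic ball of any radius, or on a spherical cap smaller than a hemisphere. A known argument \cite{SW,AF,MS} then shows that the same hypersurfaces measure volumes in all dimensions.

\begin{corollary*}
For the geometries constructed in Theorems~A and~B, the Holmes--Thompson volume of any $k$-dimensional submanifold $\Sigma$ is
$$
\frac{2^k}{k!\,\omega_k} \int_{\Gamma^k} \#(\Sigma \cap \gamma_1 \cap \dots \cap \gamma_k)\, d\mu(\gamma_1) \cdots d\mu(\gamma_k),
$$
where $\omega_k$ is the volume of the Euclidean unit $k$-ball. For a Riemannian metric this is the Riemannian volume of $\Sigma$.
\end{corollary*}

\noindent {\sl Part II. The hypersurfaces that give a prescribed metric.}
On a surface the curves in~(\ref{Crofton}) must be the geodesics \cite[Theorem~B]{AB}. In higher dimensions the metric is far from determining the family, even when it is Euclidean.

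\begin{theoremc*}
Let $n \geq 3$ and let $F$ be zonoidal at $x$. Take finitely many germs of hypersurfaces through $x$ with distinct tangent hyperplanes. Then the hypersurface geometry in Theorem~A can be chosen so that each of these germs has second-order contact at $x$ with one of its members.
\end{theoremc*}

The proofs rest on the Nash--Moser theorem. In Section~3 we show that the hemispherical transform turns the linearization of~(\ref{Crofton}) into a transport equation, perturbed by a nonlocal first-order operator in the direction variable. In Section~4 we solve this equation with tame estimates, by differentiating it in a frame in which every further derivative adds a positive term. This use of positivity goes back to Moser \cite{Moser}; see \cite{CCSWY} for its application to isometric embeddings. The idea of mixing derivatives in position and velocity to obtain the frame is borrowed from the theory of hypocoercivity \cite{Villani}.

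%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Hypersurface geometries as families of level sets}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we turn~(\ref{Crofton}) into an equation for a function. Throughout, $\nabla$ is the gradient in $x$, and the words {\sl even} and {\sl odd} refer to the variable in $S$.

\begin{lemma}\label{level-sets}
Let $f(x,\theta) = f_\theta(x)$ be a smooth odd function on $B \times S$. Suppose that $\nabla f_\theta$ never vanishes and that, for each $x$, the map $\theta \mapsto \nabla f_\theta(x)/|\nabla f_\theta(x)|$ is a diffeomorphism of $S$. Then the level sets of the functions $f_\theta$ form a hypersurface geometry on the interior $B^\circ$ of $B$, and
$$
F(x,v) = \int_S |\nabla f_\theta(x) \cdot v|\, d\theta
$$
satisfies~(\ref{Crofton}) for a smooth positive measure.
\end{lemma}

\Proof
The map $(x,\theta) \mapsto (\theta, f_\theta(x))$ is a submersion, so it sends $B^\circ \times S$ onto an open subset of $S \times \R$. Let $\Gamma$ be the quotient of this set by $(\theta,t) \mapsto (-\theta,-t)$, and let $\mu$ be the push-forward of $d\theta\, dt$. To the class of $(\theta,t)$ corresponds the hypersurface $\{f_\theta = t\}$.

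By hypothesis, a contact element at $x$ is the kernel of $df_\theta(x)$ for exactly one pair $\pm\theta$, and this identifies $PT^*B^\circ$ with $B^\circ \times S/\pm$. Hence we have a hypersurface geometry. The total variation of $f_\theta \circ c$ is the integral over $t$ of the number of solutions of $f_\theta \circ c = t$. Integrating this identity in $\theta$ gives~(\ref{Crofton}).
\qed

\medskip
\noindent {\bf Example.}
The function $f^0_\theta(x) = \int_0^{\theta \cdot x} m(\theta,t)\, dt$ gives the hyperplanes and the metric~(\ref{BP}). The restriction of $f^0_\theta$ to $\partial B$ has only two critical points, both nondegenerate. This persists for $f$ near $f^0$, so the hypersurfaces that we construct are discs.

\medskip
We look for $f$ in the form $f^0 + \varphi$. It is convenient to let $\varphi$ be defined on a closed manifold. Set $\T = \R^n/(8\mathbb{Z})^n$, regard the ball $\{|x| \leq 3\}$ as a subset of $\T$, and put $P = \T \times S$. Extend $m(\theta,\theta \cdot x)$ from $B \times S$ to a smooth, even, positive function $\tilde m$ on $P$. For a smooth odd real function $\varphi$ on $P$ let
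$$
p(x,\theta) = \tilde m(x,\theta)\,\theta + \nabla \varphi(x,\theta) .
$$
Over $B$ this is $\nabla(f^0 + \varphi)$. If $\varphi$ lies in a small neighborhood $\cU$ of zero, then $\theta \mapsto p/|p|$ is a diffeomorphism of $S$ for each $x$. Denote its inverse by $\xi \mapsto \Theta(x,\xi)$ and the Jacobian of this inverse by $j(x,\xi)$. For $(x,v) \in B \times S$ define
\begin{equation}\label{Phi}
\Phi(\varphi)(x,v) = \int_S |p(x,\theta) \cdot v|\, d\theta = \int_S |\xi \cdot v|\, |p(x,\Theta(x,\xi))|\, j(x,\xi)\, d\xi .
\end{equation}
Then $\Phi(0) = F_0$ and, by Lemma~\ref{level-sets}, {\sl any Finsler metric whose restriction to $B \times S$ is in the image of $\Phi$ is a Crofton metric on $B^\circ$.}

We shall also need the matrix-valued function
\begin{equation}\label{h}
h(x,\xi) = \Pi_\xi\, \frac{\nabla p}{|p|}\big(x,\Theta(x,\xi)\big)\, \Pi_\xi ,
\end{equation}
where $\Pi_\xi$ is the orthogonal projection onto $\xi^\perp$. It is odd, and it vanishes on all of $P$ when $\varphi = 0$. For $x \in B$ it is, up to sign, the Euclidean second fundamental form at $x$ of the member of the family with normal $\xi$.

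We use the language of tame maps from \cite{Hamilton}. Differential operators, composition, and inversion of diffeomorphisms of $P$ are smooth tame operations \cite[Section~II.2]{Hamilton}. The cosine transform is tame, since it is bounded on $L^2(S)$ and commutes with rotations. Therefore $\Theta$, $j$ and $h$ are smooth tame functions of $\varphi$, and $\Phi$ is a smooth tame map from $\cU$ to the space of smooth even functions on $B \times S$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The variation of a Crofton formula}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The derivative of $\Phi$ is expressed through the hemispherical and Funk transforms
$$
H\chi(v) = \int_S \sign(\xi \cdot v)\, \chi(\xi)\, d\xi, \qquad R\chi(v) = \int_{S \cap v^\perp} \chi .
$$
Their eigenvalues are given by the Funk--Hecke formula (see \cite[Section~3.4]{Groemer}). Put $c_n = 2\pi^{(n-2)/2}$ and
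$$
a(\ell) = \frac{\Gamma((\ell+1)/2)}{\Gamma((\ell+n-1)/2)}, \qquad b(\ell) = \frac{\Gamma((\ell+n)/2)}{\Gamma(\ell/2)}, \quad b(0) = 0 .
$$
On spherical harmonics of even degree $\ell$, the operator $R$ is multiplication by $c_n \ii^{\ell} a(\ell)$. On those of odd degree $\ell$, the operator $H$ is multiplication by $c_n \ii^{\ell-1}/b(\ell)$. In particular $H$ is a tame automorphism of the space of smooth odd functions. All these operators act on functions on $P$ with $x$ as a parameter.

Let $X = v \cdot \nabla$ be the generator of straight-line motion on $P$.

\begin{lemma}\label{variation}
Let $\varphi \in \cU$, let $\dot\varphi$ be a smooth odd function on $P$, and put $\chi(x,\xi) = j(x,\xi)\, \dot\varphi(x,\Theta(x,\xi))$ and $\psi = H\chi$. Then, on $B \times S$,
$$
D\Phi(\varphi)\dot\varphi = X\psi - A_h\psi, \qquad \mbox{where} \quad A_h \psi = 2\sum_{i,k} v_i v_k\, R\big(h_{ik}\, H^{-1}\psi\big) .
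$$
\end{lemma}

\Proof
Differentiating~(\ref{Phi}) and changing variables in $H\chi$, we get
$$
D\Phi(\varphi)\dot\varphi = \int_S \sign(p \cdot v)\, X\dot\varphi\; d\theta, \qquad \psi = \int_S \sign(p \cdot v)\, \dot\varphi\; d\theta .
$$
Zero is a regular value of $\theta \mapsto p \cdot v$, so we may differentiate the sign:
$$
X\psi = D\Phi(\varphi)\dot\varphi + 2\int_S \delta(p \cdot v)\, (\nabla p)(v,v)\, \dot\varphi\; d\theta .
$$
In the variable $\xi = p/|p|$ we have $\delta(p \cdot v) = \delta(\xi \cdot v)/|p|$, and $\Pi_\xi v = v$ on the support of this distribution. The last term is thus $2\sum v_i v_k R(h_{ik}\chi)$.
\qed

\medskip
The point of the lemma is that $A_h$ contains no derivatives in $x$. We now show that it behaves much like a real vector field on $S$.

Let $N$ be the operator that multiplies spherical harmonics of degree $\ell$ by $\ell$, and let $W = \exp(\ii\pi N/2)$. For a smooth real function $g$ on $S$ define
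$$
T_g = W\, a(N)\, g\, b(N)\, W^{-1} .
$$
The eigenvalues above show that, on odd functions,
\begin{equation}\label{A}
A_h = 2\ii \sum_{i,k} v_i v_k\, T_{h_{ik}} .
\end{equation}
We use~(\ref{A}) to define $A_h$ on all smooth complex functions on $P$. When $h$ is odd, $A_h$ exchanges even and odd functions, just as $X$ does. The rotation fields $\Omega_{ik} = v_i \partial_{v_k} - v_k \partial_{v_i}$ commute with $N$, so
\begin{equation}\label{rotations}
[\Omega_{ik}, T_g] = T_{\Omega_{ik} g} .
\end{equation}

\begin{lemma}\label{bounds}
There are $r_0$ and $C$ such that, for all smooth real functions $g,z,z'$ on $S$,
\begin{gather*}
\|T_g\|_{H^1 \to L^2} + \|T_g - T_g^*\|_{L^2 \to L^2} \leq C \|g\|_{C^{r_0}}, \\
\big\| [z,T_g] \big\|_{L^2 \to L^2} \leq C \|z\|_{C^{r_0}} \|g\|_{C^{r_0}}, \\
\big\| [z',[z,T_g]] \big\|_{H^{-1} \to L^2} \leq C \|z'\|_{C^{r_0}} \|z\|_{C^{r_0}} \|g\|_{C^{r_0}} .
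\end{gather*}
\end{lemma}

\Proof
We have $N = (-\Delta_S + (n-2)^2/4)^{1/2} - (n-2)/2$, a self-adjoint elliptic pseudodifferential operator of order one. By Stirling's formula, $a$ and $b$ are real symbols of orders $1 - n/2$ and $n/2$. Hence $a(N)$ and $b(N)$ are pseudodifferential operators of these orders with real principal symbols \cite[Chapter~XII]{Taylor}. By Egorov's theorem \cite[Chapter~VIII]{Taylor}, conjugation by $W$ preserves pseudodifferential operators and their orders, and composes principal symbols with the geodesic flow at time $\pm\pi/2$.

Thus $T_g$ has order one and real principal symbol. It follows that $T_g - T_g^*$ and $[z,T_g]$ have order zero, and that $[z',[z,T_g]]$ has order $-1$. So the four operators are bounded as stated. They depend multilinearly on $g,z,z'$, and the dependence is separately continuous by the closed graph theorem. A separately continuous multilinear map on Fr\'echet spaces is continuous, which gives $r_0$ and $C$.
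\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Solution of the linearized equation}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We must solve $(X - A_h)\psi = g$ over $B$. The difficulty is that the smallness required of $h$ must not depend on the number of derivatives being estimated. We shall modify the equation outside $B$ so that it becomes uniquely solvable on $P$.

Let $Y_1, Y_2, \dots$ be the list of the fields $\partial_{x_i}$ and $\Omega_{ik}$, $i<k$. They are divergence-free and span every tangent space of $P$. For a word $J = (l_1, \dots, l_s)$ write $Y^J = Y_{l_1} \cdots Y_{l_s}$. Put $|u|_s^2 = \sum_{|J| \leq s} |Y^J u|^2$, and let $\|u\|_s$ be the $L^2$ norm of the function $|u|_s$. These are the Sobolev norms on $P$.

Choose a smooth map $y : \T \to \R^n$ with $y(x) = x$ for $|x| \leq 3$, and put $\tau = y(x) \cdot v$. Choose a smooth function $\zeta : \T \to [0,1]$ whose zero set is $B$ and which equals $1$ outside $\{|x| < 2\}$. Since $X\tau = 1$ for $|x| \leq 2$, there is a constant $K > 0$ with
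\begin{equation}\label{K}
\tfrac12 X(e^\tau) + K\zeta^2 \geq \tfrac12 e^{-2} \quad \mbox{on } P .
\end{equation}
For any smooth real matrix-valued function $h$ on $P$ define
$$
\cL_h u = (X - A_h)(e^\tau u) + \cV u + K\zeta^2 u, \qquad \cV u = -\sum_l Y_l(\zeta^2 Y_l u) .
$$
The last two terms vanish over $B$.

\begin{proposition}\label{linear}
Let $r = r_0 + 2$. There is an $\varepsilon_0 > 0$ such that, if $\|h\|_{C^r} < \varepsilon_0$, then $\cL_h$ is a bijection of $C^\infty(P)$ and
\begin{equation}\label{tame}
\|\cL_h^{-1} g\|_s \leq C_s \big( \|g\|_s + \|h\|_{C^{s+r}} \|g\|_0 \big), \qquad s = 0,1,2,\dots
\end{equation}
The constants $C_s$ do not depend on $h$ or $g$.
\end{proposition}

The proof needs two lemmas. Assume from now on that $\|h\|_{C^r} \leq 1$, and write
$$
G = e^\tau X, \qquad \cA u = A_h(e^\tau u),
$$
so that $\cL_h = G - \cA + \cV + X(e^\tau) + K\zeta^2$.

Let $V_i = \sum_k v_k \Omega_{ki}$ be the components of the gradient on $S$. For a constant $\delta > 0$ consider the $2n$ vector fields
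$$
Z_i = \partial_{x_i} + \delta V_i, \qquad Z_{n+i} = \delta e^{-\tau} V_i \qquad (1 \leq i \leq n).
$$
They span every tangent space of $P$. Moreover, we can write $Z_\alpha = \sum_l z_\alpha^l Y_l$ with {\sl $z_\alpha^l$ constant whenever $Y_l$ is one of the $\partial_{x_i}$.}

\begin{lemma}\label{frame}
If $\delta$ is small enough, there is a $c_1 > 0$ such that every smooth function $u$ satisfies
$$
\re \sum_\alpha \big([Z_\alpha, G]u\big)\, \overline{Z_\alpha u} \;\geq\; c_1 \sum_\alpha |Z_\alpha u|^2
$$
at all points with $|x| \leq 2$.
\end{lemma}

\Proof
It is enough to consider real $u$. Write $\nabla u = \lambda v + \sigma$ with $\sigma \perp v$, and put $\kappa = (V_1 u, \dots, V_n u)$ and $x' = x - \tau v$. Both $\kappa$ and $x'$ are orthogonal to $v$. A direct computation gives
\begin{gather*}
[\partial_{x_i}, G]u = e^\tau \lambda v_i, \qquad [V_i, G]u = e^\tau(\sigma_i + \lambda x'_i), \\
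[e^{-\tau} V_i, G]u = \sigma_i + \lambda x'_i + \kappa_i .
\end{gather*}
The left-hand side of the inequality is therefore
$$
e^\tau \lambda^2 + \delta e^\tau |\sigma|^2 + \delta^2 e^{-\tau} |\kappa|^2 + \delta e^\tau \lambda\, x' \cdot \sigma + \delta^2 (e^\tau + e^{-\tau})\, (\sigma + \lambda x') \cdot \kappa .
$$
As a quadratic form in $(\lambda, \sqrt{\delta}\,\sigma, \delta\kappa)$, it has diagonal coefficients at least $e^{-2}$ and off-diagonal coefficients $O(\sqrt{\delta})$. For small $\delta$ it is thus a uniformly positive-definite form in $du$.
\qed

\medskip
Fix such a $\delta$. For a word $I = (\alpha_1, \dots, \alpha_s)$ write $Z^I = Z_{\alpha_1} \cdots Z_{\alpha_s}$, and let $I_k$ be the word with the $k$-th letter deleted. Define $J_k$ in the same way. For $s \geq 1$ put
$$
E_s = \|u\|_{s-1} + \|h\|_{C^{s+r}} \|u\|_0 .
$$
The sign $\equiv$ will denote equality up to a term of $L^2$ norm at most $C_s E_s$.

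\begin{lemma}\label{commutator}
For all $\alpha$ we have $\|[Z_\alpha, \cA]u\|_0 \leq C \|h\|_{C^r} \|u\|_1$. For $|I| = s \geq 1$ we have
$$
[Z^I, G - \cA]u \equiv \sum_{k=1}^s [Z_{\alpha_k}, G - \cA]\, Z^{I_k} u .
$$
\end{lemma}

\Proof
By~(\ref{A}) and~(\ref{rotations}), the iterated commutator of $\cA$ with $q$ of the fields $Y_l$ is a linear combination of operators $z T_g z'$. Here $z$ and $z'$ are fixed smooth functions, and $g$ is a derivative of order at most $q$ of an entry of $h$. By Lemma~\ref{bounds}, this commutator maps $H^1(P)$ to $L^2(P)$ with norm at most $C_q \|h\|_{C^{q+r_0}}$. The first assertion now follows from Lemma~\ref{bounds} and the identity
\begin{equation}\label{ZA}
[Z_\alpha, \cA] = \sum_l \big( z_\alpha^l\, [Y_l, \cA] + [z_\alpha^l, \cA]\, Y_l \big) .
\end{equation}

The second assertion is elementary for the vector field $G$, so consider $\cA$. Leibniz's rule and the interpolation inequality
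$$
\|h\|_{C^{r+q}} \|u\|_{s-1-q} \leq C_s \big( \|h\|_{C^r} \|u\|_{s-1} + \|h\|_{C^{r+s-1}} \|u\|_0 \big), \qquad 0 \leq q \leq s-1,
$$
show that $[Y^J, \cA]u \equiv \sum_k [Y_{l_k}, \cA] Y^{J_k} u$ when $|J| = s$. They also show that $[zY^J, \cA]u \equiv 0$ when $|J| < s$ and $z$ is a fixed smooth function.

Up to an operator of order $s-1$, we have $Z^I = \sum_{|J|=s} z^J Y^J$, where $z^J = z_1 \cdots z_s$ and $z_k = z_{\alpha_k}^{l_k}$. Hence
\begin{align*}
[Z^I, \cA]u \equiv {} & \sum_{J,k} z^J\, [Y_{l_k}, \cA]\, Y^{J_k} u \\
& + \sum_{J,k} z_1 \cdots z_{k-1}\, [z_k, \cA]\, z_{k+1} \cdots z_s\, Y^J u .
\end{align*}
In each term we move all the functions other than $z_k$ to the right, next to $Y^{J_k}$.

In the first sum, this produces commutators of functions with $[Y_{l_k}, \cA]$. They are bounded on $L^2$ and act on derivatives of $u$ of order $s-1$.

A term of the second sum vanishes unless $z_k$ is nonconstant, in which case $Y_{l_k}$ is a rotation. Up to lower order, $Y^J = Y_{l_k} Y^{J_k}$. Moving the functions produces double commutators $[z',[z_k,\cA]]$. By Lemma~\ref{bounds} these gain one derivative on $S$, which compensates for $Y_{l_k}$.

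All the errors are therefore at most $C_s \|u\|_{s-1}$, and
$$
[Z^I, \cA]u \equiv \sum_{J,k} \big( z_k\, [Y_{l_k}, \cA] + [z_k, \cA]\, Y_{l_k} \big)\, z^{J_k} Y^{J_k} u .
$$
By~(\ref{ZA}), this is $\equiv \sum_k [Z_{\alpha_k}, \cA] Z^{I_k} u$.
\qed

\medskip
\noindent {\it Proof of Proposition~\ref{linear}.\ }
We begin by fixing $\varepsilon_0$. By~(\ref{A}) and Lemma~\ref{bounds}, $\cA + \cA^*$ has norm at most $C\|h\|_{C^r}$ on $L^2(P)$. Integration by parts and~(\ref{K}) give, for $\varepsilon_0$ small and $c_0 = e^{-2}/4$,
\begin{equation}\label{energy0}
\re \langle \cL_h w, w \rangle \geq c_0 \|w\|_0^2 + \sum_l \|\zeta Y_l w\|_0^2 .
\end{equation}
Next we use Lemma~\ref{frame} where $|x| \leq 2$, the equality $\zeta = 1$ elsewhere, and the first assertion of Lemma~\ref{commutator}. Since $\|w\|_1^2 \leq C(\sum_\alpha \|Z_\alpha w\|_0^2 + \|w\|_0^2)$, we obtain, after decreasing $\varepsilon_0$,
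\begin{equation}\label{energy1}
\re \sum_\alpha \big\langle [Z_\alpha, G - \cA]w, Z_\alpha w \big\rangle \geq -C \big\| \zeta |w|_1 \big\|_0^2 - C\|w\|_0^2 .
\end{equation}
Both inequalities hold for all smooth $w$. No further condition will be imposed on $\varepsilon_0$.

\smallskip
{\sl The a priori estimate.} Let $u$ be smooth and $g = \cL_h u$. Then~(\ref{energy0}) gives $c_0\|u\|_0 \leq \|g\|_0$. For $s \geq 1$ we bound from below
$$
\re \sum_{|I|=s} \langle Z^I g, Z^I u \rangle = \re \sum_{|I|=s} \langle \cL_h Z^I u, Z^I u \rangle + \re \sum_{|I|=s} \big\langle [Z^I, \cL_h]u, Z^I u \big\rangle .
$$
Put $D_s = \big\| \zeta |u|_s \big\|_0$. By~(\ref{energy0}), and because the $Z_\alpha$ span, the first sum on the right is at least
$$
c_s \big( \|u\|_s^2 + D_{s+1}^2 \big) - C_s \big( \|u\|_{s-1}^2 + D_s^2 \big)
$$
for some $c_s > 0$.

In the second sum, the zero-order terms of $\cL_h$ contribute $O(E_s \|u\|_s)$. Since $Z^I u \equiv Z_{\alpha_k} Z^{I_k} u$, Lemma~\ref{commutator} shows that $G - \cA$ contributes
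$$
s \sum_{|I'| = s-1} \re \sum_\alpha \big\langle [Z_\alpha, G - \cA] Z^{I'} u,\, Z_\alpha Z^{I'} u \big\rangle + O(E_s \|u\|_s) .
$$
By~(\ref{energy1}) this is at least $-C_s (D_s^2 + E_s \|u\|_s)$.

To treat $\cV$, let $\beta = \zeta + |\nabla\zeta| + |\nabla^2\zeta|$. Leibniz's rule gives the pointwise bound
$$
\big| [Z^I, \cV]u \big| \leq C_s \big( \zeta\beta\, |u|_{s+1} + \beta\, |u|_s + |u|_{s-1} \big) .
$$
So the contribution of $\cV$ is at most
$$
\tfrac14 c_s D_{s+1}^2 + C_s \int_P \beta\, |u|_s^2 + C_s E_s \|u\|_s
$$
in absolute value. The continuous function $\beta$ vanishes on the zero set of $\zeta$. By compactness, for each $\eta > 0$ there is a $C_\eta$ with $\beta \leq \eta + C_\eta \zeta^2$. Taking $\eta$ small in terms of $s$ and collecting terms, we find
$$
\tfrac12 c_s \big( \|u\|_s^2 + D_{s+1}^2 \big) \leq C_s D_s^2 + C_s \big( \|g\|_s + E_s \big) \|u\|_s .
$$
One integration by parts gives $D_s^2 \leq C_s D_{s+1} \|u\|_{s-1}$. Hence the term $C_s D_s^2$ can be absorbed, and
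$$
\|u\|_s \leq C_s \big( \|g\|_s + \|u\|_{s-1} + \|h\|_{C^{s+r}} \|u\|_0 \big) .
$$
By induction on $s$, $u$ satisfies the bound in~(\ref{tame}).

\smallskip
{\sl Existence.} Let $\Delta = \sum_l Y_l^2$ be the Laplacian of $P$, and let $\eta > 0$. The operator $\cL_h - \eta\Delta$ is the sum of a self-adjoint elliptic operator of order two and an operator that maps $H^{s+1}$ to $H^s$ for all $s \geq 0$. It is therefore Fredholm of index zero from $H^{s+2}$ to $H^s$. It is injective by~(\ref{energy0}). So for each smooth $g$ there is a smooth $u_\eta$ with $(\cL_h - \eta\Delta)u_\eta = g$.

The new term has a good sign in~(\ref{energy0}). In the estimate of order $s$ it contributes at least
$$
\eta \Big( \sum_{l,I} \|Y_l Z^I u\|_0^2 - C_s \|u\|_{s+1} \|u\|_s \Big) \geq -\eta\, C_s' \|u\|_s^2 ,
$$
which is absorbed once $\eta$ is small in terms of $s$. Thus $u_\eta$ stays bounded in every Sobolev space as $\eta \to 0$. A subsequence converges to a smooth solution of $\cL_h u = g$, and this solution is unique by~(\ref{energy0}).
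\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Construction of Crofton formulas}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We use the Nash--Moser theorem in the following form.

\begin{theorem}[{Hamilton \cite[Theorem III.1.1.3]{Hamilton}}]\label{NM}
Let $\Psi$ be a smooth tame map from an open subset of a tame Fr\'echet space to a tame Fr\'echet space. If the derivatives of $\Psi$ admit a smooth tame family of right inverses, then the image of each neighborhood of a point $\varphi$ contains a neighborhood of $\Psi(\varphi)$.
\end{theorem}

The spaces of smooth even or odd functions on $P$ and on $B \times S$ are tame, being tame direct summands of the spaces of all smooth functions.

\medskip
\noindent {\it Proof of Theorem~B.\ }
Since $h = 0$ at $\varphi = 0$, we may shrink $\cU$ so that $\|h\|_{C^r} < \varepsilon_0$ on $\cU$. The operators $\cL_h$ form a smooth tame family. Their inverses are tame by Proposition~\ref{linear}. They are also continuous in $h$, because
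$$
\cL_h^{-1} - \cL_{h'}^{-1} = \cL_h^{-1} (\cL_{h'} - \cL_h)\, \cL_{h'}^{-1} .
$$
By \cite[Theorem~II.3.1.1]{Hamilton}, the inverses form a smooth tame family.

Let $g$ be a smooth, even, real function on $B \times S$. Extend it to $\tilde g$ on $P$ by Seeley's extension operator \cite{Seeley}, which is linear and tame. Let $\psi$ be the real part of the odd part of $e^\tau \cL_h^{-1} \tilde g$. The operator $X - A_h$ exchanges parities, does not move the point $x$, and is real on odd functions. Hence $(X - A_h)\psi = g$ over $B$. Define
$$
(\cR(\varphi) g)(x,\theta) = \Big( \frac{H^{-1}\psi}{j} \Big) \Big( x, \frac{p(x,\theta)}{|p(x,\theta)|} \Big) .
$$
By Lemma~\ref{variation}, $\cR(\varphi)$ is a right inverse of $D\Phi(\varphi)$. It is a composition of smooth tame maps, so Theorem~\ref{NM} applies.

Thus the image of $\Phi$ contains a $C^\infty$ neighborhood of $F_0$ in the space of even functions on $B \times S$. Any such neighborhood contains all the smooth even functions in some $C^k$ ball about $F_0$. Lemma~\ref{level-sets} completes the proof.
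\qed

\medskip
\noindent {\it Proof of Theorem~A.\ }
The condition is necessary by the cosine-transform formula of \cite[Section~2]{AB}. Conversely, take coordinates centered at a point where $F$ is zonoidal. The constant metric $F_0(x,v) = F(0,v)$ has the form~(\ref{BP}), with $m$ depending only on $\theta$. As $\varepsilon \to 0$, the metrics $F^\varepsilon(x,v) = F(\varepsilon x, v)$ converge to $F_0$ in $C^\infty(B \times S)$. By the proof of Theorem~B, for small $\varepsilon$ the metric $F^\varepsilon$ is given by a function $f$ as in Lemma~\ref{level-sets}. The functions $\varepsilon f_\theta(x/\varepsilon)$ then give $F$ on the ball of radius $\varepsilon$.
\qed

\medskip
\noindent {\it Proof of the Corollary.\ }
Apply the area formula to $(f_{\theta_1}, \dots, f_{\theta_k}) : \Sigma \to \R^k$ and integrate over the $\theta_i$. The integral over $\Gamma^k$ becomes
$$
\int_\Sigma \int_{S \times \dots \times S} |df_{\theta_1} \wedge \dots \wedge df_{\theta_k}|\, d\theta_1 \cdots d\theta_k .
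$$
The dual unit ball in $T_x^*\Sigma$ has support function $v \mapsto \int_S |df_\theta(v)|\, d\theta$. By the formula for the volume of a zonoid \cite[Section~5.3]{Schneider}, its volume is $2^k/k!$ times the inner integral. The Holmes--Thompson density is this volume divided by $\omega_k$.
\qed

\medskip
\noindent {\it Proof of Theorem~C.\ }
Keep the notation of the proof of Theorem~A, and take $\tilde m = m(\theta)$. Let $\xi_1, \dots, \xi_q$ be unit normals to the given germs. Write the $i$-th germ as a graph over $\xi_i^\perp$,
$$
\xi_i \cdot x = -\tfrac12 Q_i(x,x) + O(|x|^3),
$$
where $Q_i$ is a quadratic form on $\xi_i^\perp$. Let $\mathcal Q$ be the space of all $q$-tuples of such forms, and put $\Lambda(\varphi) = (h(0,\xi_i))_i \in \mathcal Q$. By~(\ref{h}), the member of the family through $0$ with normal $\xi_i$ has the same expansion with $h(0,\xi_i)$ in place of $Q_i$. Rescaling multiplies $Q_i$ by $\varepsilon$. So we must solve
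$$
\Phi(\varphi) = F^\varepsilon, \qquad \Lambda(\varphi) = (\varepsilon Q_1, \dots, \varepsilon Q_q)
$$
for some small $\varepsilon$. It suffices to show that Theorem~\ref{NM} applies to $(\Phi,\Lambda)$ near $\varphi = 0$.

We claim that $D\Lambda(0)$ maps the kernel of $D\Phi(0)$ onto $\mathcal Q$. The $i$-th component of $D\Lambda(0)\dot\varphi$ is the restriction of $\nabla^2\dot\varphi(0,\xi_i)/m(\xi_i)$ to $\xi_i^\perp$.

Fix $i$ and, using $n \geq 3$, two orthonormal vectors $e,e' \in \xi_i^\perp$. Let $w(\xi)$ be a smooth odd function on $\R^n \setminus 0$, homogeneous of degree $2-n$. For $x \in B$ put
$$
\dot\varphi(x,\xi) = \tfrac12 \big( (x \cdot e)\, \partial_{e'} - (x \cdot e')\, \partial_e \big)^2 w(\xi),
$$
where the derivatives act on $\xi$, and extend $\dot\varphi$ to an odd function on $P$. For fixed $x \in B$, the field $\xi \mapsto \nabla\dot\varphi(x,\xi)$ has the form $e\,\partial_{e'}w_1 - e'\,\partial_e w_1$. It is therefore divergence-free, and it is homogeneous of degree $-n$. Consequently,
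$$
D\Phi(0)\dot\varphi = \int_S \sign(\xi \cdot v)\, v \cdot \nabla\dot\varphi\; d\xi = \int_S \operatorname{div}_\xi \big( |\xi \cdot v|\, \nabla\dot\varphi \big)\, d\xi = 0 .
$$
The last equality holds because a locally Lipschitz field that is homogeneous of degree $1-n$ has the same flux through all spheres about the origin.

We can take $w$ supported in a narrow cone about $\pm\xi_i$, with any prescribed Hessian at $\xi_i$ in the plane of $e$ and $e'$. The $i$-th component of $D\Lambda(0)\dot\varphi$ is then an arbitrary quadratic form in $x \cdot e$ and $x \cdot e'$, and the other components vanish. Such elements span $\mathcal Q$, which proves the claim.

Choose a linear map $\cK_0 : \mathcal Q \to \ker D\Phi(0)$ with $D\Lambda(0)\cK_0 = {\rm Id}$. Put $\cK = \cK_0 - \cR\, D\Phi\, \cK_0$, where $\cR$, $D\Phi$ and $D\Lambda$ are now evaluated at $\varphi$. The map $\cK$ takes values in $\ker D\Phi$, and $D\Lambda\, \cK$ is invertible for $\varphi$ near $0$. Then
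$$
(g, Q) \longmapsto \cR g + \cK\, (D\Lambda\, \cK)^{-1} (Q - D\Lambda\, \cR g)
$$
is a smooth tame family of right inverses of $(D\Phi, D\Lambda)$.
\qed

%%%%%%%%%%%%%%%%%%%%%%%
\section{Final Remarks}
%%%%%%%%%%%%%%%%%%%%%%%

One can see directly why the relation between the family and the geodesics changes in dimension three. For the metric of Lemma~\ref{level-sets}, the computation in Lemma~\ref{variation} puts the Euler--Lagrange equation of a curve $c$ in the form
$$
\int_S \delta\big( (f_\theta \circ c)' \big)\, (f_\theta \circ c)''\, \nabla f_\theta\; d\theta = 0 .
$$
On a surface only one member of the family is tangent to $c$ at each point, and a geodesic must follow it. In higher dimensions the equation only balances the accelerations of $c$ relative to all the tangent members. For the same reason a hypersurface may cross a short geodesic twice, so~(\ref{Crofton}) does not provide an embedding of the distance in $L^1$.

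If signs are allowed, Theorem~A says something about every Finsler metric. The cosine transform is bijective on smooth even functions \cite{Groemer}. Hence, in coordinates, $F + C|v|$ is zonoidal at a given point when $C$ is large. Every Finsler metric is therefore locally the difference of a Crofton metric and a Euclidean one.

A single family with a smooth signed measure is not always enough. In such a formula, if the density whose cosine transform is $F(x,\cdot)$ vanishes at one contact element, then it vanishes at all the contact elements of the member tangent to it. For $n \geq 3$, the cosine transform of a nonnegative density with an isolated zero in $PT^*M$ is still a Finsler metric, and it admits no such formula.

Our theorems are local or perturbative, and we have not solved the global problem. On a surface, it asks whether the geodesics form a manifold. Theorem~C suggests that the answer is of a different kind when $n \geq 3$.

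\begin{question}
Is every compact Riemannian manifold that is simple (strictly convex boundary, no conjugate points, simply connected) a Crofton manifold in its interior? Which metrics near the round metric on real projective space are Crofton metrics?
\end{question}

The Corollary measures $k$-dimensional volume with $k$-tuples of hypersurfaces. For $k = n-1$ one can instead use the geodesics, of which exactly one is tangent to each line element. Theorem~A gives the corresponding statement for $k = 1$.

\begin{question}
For $1 < k < n-1$, does Riemannian $k$-volume locally satisfy a Crofton formula for a family of submanifolds of codimension $k$ with exactly one member tangent to each $(n-k)$-plane?
\end{question}

\end{document}
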